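\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\La}{\Lambda}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cc}{{\rm c}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lt}{\lesssim_\tau}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}

\title[Entanglement Entropy of a Harmonic Crystal]{Area Law and Corner Logarithm for the\\ Entanglement Entropy of a Harmonic Crystal}
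\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the ground state of a stable quantum harmonic crystal without pinning, and hence without a spectral gap. In every dimension $d\ge2$ we show that the entanglement entropy of an arbitrary finite set of atoms is comparable to the size of its boundary. For a planar lattice polygon of size $L$ we prove the corner law $\sigma L-\sum_v a(K_v)\log L+c+O(L^{-\delta})$, whose logarithmic term was predicted by Casini and Huerta. The corner function $a$ is strictly positive and depends on the interaction only through its elastic tensor. The proof writes the entropy as an average of log-determinants, which are decomposed in space and renormalised one length scale at a time.
\end{abstract}

\maketitle

\section{Introduction}

Even at zero temperature, a part of a quantum crystal is in a mixed state, and the entropy of that state measures its entanglement with the rest of the crystal. The observation that this entropy grows like the surface and not like the volume was first made for coupled harmonic oscillators \cite{BKLS86,Sre93}. Most proofs of such area laws use a spectral gap \cite{ECP10}. A crystal has no gap, because long acoustic waves cost arbitrarily little energy. This paper determines the behaviour of the entropy in that gapless setting.

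To describe the problem, let $\Omega$ be a planar polygon with angles $\theta_v$, and let $S(L\Omega)$ be the ground state entropy of the atoms in $L\Omega$; definitions follow in \S\,\ref{sec:results}. For scalar displacements, Casini and Huerta \cite{CH07} used a replica calculation in the continuum, supported by lattice numerics, to predict that
\begin{equation}\label{eq:CH}
S(L\Omega)=\sigma L-\sum_v a(\theta_v)\log L+O(1).
\end{equation}
The coefficient $\sigma$ depends on all the force constants, whereas the function $a$ should be universal. A similar term had been found for a different class of critical points in \cite{FM06}. Corner functions have since become a standard way to characterise quantum critical points in two dimensions; see for example \cite{BMW15,HHC16}.

A proof of \eqref{eq:CH} has to isolate a logarithm beneath a much larger, non-universal term. Moreover, the covariances of the ground state decay slowly, and the entropy is the trace of a function that is not differentiable at the point where almost all eigenvalues accumulate.

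Our approach starts from an idea of Braun, Duong and Ortner \cite{BDO20}, who studied the classical vibrational entropy of a point defect. They precondition a log-determinant by a fractional power of the homogeneous Hessian and write it as a sum over atoms instead of eigenvalues. They then prove that the site terms are local, and subtract a reference contribution from each of them before summing. This becomes applicable here because the quantum entropy is an average of classical log-determinants,
\[
S(A)=\frac12\int_0^1\log\det\,(\Sigma_x)_A\,dx ,
\]
with explicit positive operators $\Sigma_x$. The ``defect'' is now the whole boundary of $A$. We therefore decompose in space separately on each length scale, and take the half-planes bounded by the edges as references. What remains is concentrated at the corners, where each of the $\log L$ scales contributes asymptotically the same amount. These estimates deteriorate as $x\to1$. We control that regime by a second spatial decomposition, into boundary bonds, which also gives the area law in all dimensions $d \ge 2$.

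For oscillator lattices with a gap, area laws were proved in \cite{PEDC05,CEPD06}, and for disordered ones in the localised regime in \cite{NSS13,BSW19}. For ordered lattices with acoustic modes, the closest result we know is the area law of \cite{CEP07} for half-spaces, where a Fourier transform reduces the problem to chains. We know of no earlier proof for general sets, and of no proof of \eqref{eq:CH}. For fermions with a Fermi surface the leading term is known \cite{LSS14}. Smooth symbols on polygons produce corner terms of constant order \cite{Pfi19}. The nearest rigorous analogue of \eqref{eq:CH} is due to Bollmann \cite{Bol25}, for a regularised massless Dirac projection on cubes. There the logarithmic term is identified for polynomial test functions of degree at most three and bounded for analytic ones, which does not cover the entropy. Corner logarithms are also known for determinants of discrete Laplacians \cite{Ken00,IK22}, and our comparison with model geometries on each scale parallels the heat kernel argument of \cite{IK22}.

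\subsection*{Outline}
The model and the main results are presented in \S\,\ref{sec:results}. In \S\,\ref{sec:bonds} we develop the bond decomposition and prove the area law. The locality of the site terms is established in \S\,\ref{sec:locality}. In \S\,\ref{sec:limit} we identify their continuum limit and expand the determinants. In \S\,\ref{sec:final} we show that the corner function is positive and complete the proof of the corner law. Two auxiliary proofs are deferred to \S\,\ref{sec:appendix}.

\subsection*{General Notation}
We write $\la y\ra=1+|y|$, and $B_R(y)$ for a closed ball, with $B_R=B_R(0)$. Translation invariant operators are identified with their symbols under $\hat u(k)=\sum_\ell e^{-ik\cdot\ell}u(\ell)$. For an operator $Y$ on lattice functions, $Y_A$ is its compression to $\ell^2(A)$ and $[Y]_{\ell\ell'}$ are its blocks. The standard basis vectors are $\delta_{\ell,i}$, and $D^j$ is any product of $j$ finite differences with bounded steps.

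The singular values of $Y$ are $s_j(Y)$, and $\|Y\|_q^q=\sum_j s_j(Y)^q$. We use that $\|\cdot\|_q^q$ is subadditive for $0<q\le1$ \cite{McC67}, and that $|\det(1+Y)|\le\prod_j(1+s_j(Y))$ \cite{Sim05}.

Constants in $\lesssim$ may depend on the crystal, on the fixed polygon or wedge, and on exponents such as $p,q,\epsilon,n$. They never depend on $L$, on lattice sites or sets, or on the parameters $m$ and $x$ introduced below. With $\tau=(1-x^2)^{-1/2}$, the notation $a\lt b$ means $a\le C\tau^Cb$ for such a constant $C$.

\section{Results}\label{sec:results}

Let $\La\subset\R^d$, $d\ge2$, be a Bravais lattice with cell volume one and Brillouin zone $\B$. On displacements $u:\La\to\R^N$ we consider the Hessian
\[
\la u,Hu\ra=\sum_{\ell\in\La}\sum_{\rho\in\mathcal R}\big(u(\ell+\rho)-u(\ell)\big)\cdot\mathsf C_\rho\big(u(\ell+\rho)-u(\ell)\big).
\]
Here $\mathcal R\subset\La$ is finite, $\mathcal R\cap(-\mathcal R)=\emptyset$, and the $\mathsf C_\rho$ are non-zero real symmetric matrices. The symbol of $H$ and its long-wave limit, which encodes the elastic tensor, are
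\[
h(k)=4\sum_\rho\mathsf C_\rho\sin^2\big(\tfrac12k\cdot\rho\big),\qquad h^\cc(\xi)=\sum_\rho\mathsf C_\rho(\xi\cdot\rho)^2 .
\]
Our standing assumption is that the crystal is stable: $h(k)\ge c_0|k|^2$ on $\B$ for some $c_0>0$.

\subsection{The ground state and the area law}
Put $W=H^{1/2}$. The ground state of $\frac12\sum_\ell|p(\ell)|^2+\frac12\la u,Hu\ra$ is the Gaussian state with position covariance $\frac12W^{-1}$ and momentum covariance $\frac12W$. The entries of $W^{-1}$ are finite because $d\ge2$. For finite $A\subset\La$, let $\nu_j^2$, with $\nu_j\ge1$, be the eigenvalues of $(W^{-1})_AW_A$. The R\'enyi entropies of the restriction of the state to $A$ are given by the standard formula \cite{CH09,ECP10}
\[
S_n(A)=\sum_jf_n(\nu_j),\qquad f_n(\nu)=\frac1{n-1}\log\Big[\Big(\frac{\nu+1}2\Big)^n-\Big(\frac{\nu-1}2\Big)^n\Big].
\]
They are non-increasing in $n$. The limit $f_1(\nu)=\frac{\nu+1}2\log\frac{\nu+1}2-\frac{\nu-1}2\log\frac{\nu-1}2$ gives the von Neumann entropy $S=S_1$, and $S_{1/2}$ is the logarithmic negativity.

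A \emph{bond} is an ordered pair $b=(\ell,\ell')$ with $\ell'-\ell\in\pm\mathcal R$. We regard it as located at $\ell$. Let $\partial A$ be the set of bonds with $\ell\in A$ and $\ell'\notin A$.

\begin{theorem}\label{th:area}
Let $d\ge2$. There are $c,C>0$ such that, for all finite $A\subset\La$ and all $n\ge\frac12$,
\[
c\,|\partial A|\le S_n(A)\le C\,|\partial A| .
\]
\end{theorem}
\begin{proof}
See \S\,\ref{sec:bond-dec}.
\end{proof}

\subsection{Reduction to determinants}
For $x\in[0,1)$ and $\tau=(1-x^2)^{-1/2}$ define
\begin{equation}\label{eq:F}
\Sigma_x=\tau\begin{pmatrix}W^{-1}&x\\x&W\end{pmatrix},\qquad
F_x(A)=\log\det\,(\Sigma_x)_A=\sum_j\log\frac{\nu_j^2-x^2}{1-x^2}.
\end{equation}
Entropies of Gaussian states are often expressed as integrals of determinants \cite{JK04,CH09}. We use the following version, in which all operators and weights are positive.

\begin{lemma}\label{lem:mix}
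For $0<n\le2$ there is a probability measure $\mu_n$ on $[0,1)$, depending only on $n$, such that $\int\tau^\theta d\mu_n<\infty$ for all $\theta<2n$ and
\[
S_n(A)=\frac12\int F_x(A)\,d\mu_n(x).
\]
The measure $\mu_1$ is Lebesgue measure, and $\mu_2=\delta_0$.
\end{lemma}
The proof is given in \S\,\ref{sec:app-mix}.

\subsection{Spatial decomposition on one scale}\label{sec:sites}
Now let $d=2$. Given a positive $N\times N$ symbol $w$, set
\begin{equation}\label{eq:V}
V[w]=M^{1/2}\begin{pmatrix}w^{-1/2}&0\\0&w^{1/2}\end{pmatrix},\qquad
M=\tau\begin{pmatrix}1&x\\x&1\end{pmatrix},\qquad
\mathsf Z=\begin{pmatrix}-1&0\\0&1\end{pmatrix},
\end{equation}
so that $\Sigma_x=V[W]^*V[W]$. To separate the length scales, let $\varphi(\xi)=\exp(-2/(1-|\xi|^2))$ for $|\xi|<1$ and $\varphi=0$ otherwise. Both $\varphi$ and $\psi=(\varphi-\frac12\xi\cdot\nabla\varphi)^{1/2}$ are smooth. Fix $m_*\le1$ with $B_{2m_*}\subset\B$, and for $0<m\le m_*$ put
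\[
w_m(k)=\big(h(k)+m^2\varphi(k/m)\big)^{1/2},\qquad V_m=V[w_m],\qquad \lambda_m(k)=m\,\psi(k/m)\,w_m(k)^{-1}.
\]
The parameter $m$ acts as a mass, and $m\partial_mw_m=\lambda_m^2w_m$. We let $\lambda_m$ act on both components of $\C^{2N}=\C^N\oplus\C^N$.

For any $A\subset\La$, finite or not, let $p_A$ be the orthogonal projection onto $V_m\ell^2(A;\C^{2N})$. The \emph{site terms} are
\begin{equation}\label{eq:site}
E_m(A,\ell)=\tau\Tr\big[\mathsf Z\lambda_mp_A\lambda_m\big]_{\ell\ell}=\tau\sum_{i=1}^{2N}\mathsf Z_{ii}\,\|p_A\lambda_m\delta_{\ell,i}\|^2 .
\end{equation}
Their sum over $\ell$ is the derivative of the regularised log-determinant with respect to $\log m$ (Lemma~\ref{lem:sum}).

The continuum analogues are $w^\cc=(h^\cc+\varphi)^{1/2}$, $V^\cc=V[w^\cc]$ and $\lambda^\cc=\psi\,(w^\cc)^{-1}$. For closed $K\subset\R^2$, let $p^\cc_K$ be the orthogonal projection in $L^2(\R^2;\C^{2N})$ onto
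\[
\{V^\cc v:\ v\in H^{-1/2}\oplus H^{1/2},\ \supp v\subset K\},
\]
and put $E^\cc(K,y)=\tau\sum_i\mathsf Z_{ii}\|p_K^\cc\lambda^\cc\delta_{y,i}\|^2$, where $\delta_{y,i}$ is now a Dirac mass.

A \emph{wedge} is a closed sector with apex $0$ and opening in $(0,2\pi)$. Let $t_1,t_2$ be non-zero points on its two boundary rays, and let $P_j$ be the closed half-plane that coincides with the wedge near $t_j$. We speak of a \emph{lattice wedge} if $t_1,t_2$ can be chosen in $\La$. The site terms of a wedge $K$ do not decay along its edges, so we renormalise them before integrating:
\begin{equation}\label{eq:gamma}
\gamma_x(K)=\int_{\R^2}\Big(E^\cc(K,y)-\sum_{j=1,2}\one_{y\cdot t_j>0}\,E^\cc(P_j,y)\Big)dy,\qquad
a_n(K)=\frac12\int\gamma_x(K)\,d\mu_n(x).
\end{equation}
The crystal enters these definitions only through $h^\cc$.

\subsection{The corner law}
A \emph{lattice polygon} is a compact set $\Omega\subset\R^2$, equal to the closure of its interior, whose boundary is a finite disjoint union of simple closed polygonal curves with vertices in $\La$. Near a vertex $v$ it coincides with $v+K_v$ for a lattice wedge $K_v$. We write $\mathbf n$ for the outer normal and $\Omega_L=L\Omega\cap\La$ for $L\in\mathbb N$.

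\begin{theorem}\label{th:main}
Let $d=2$ and $0<n\le2$.

(1) For every lattice wedge $K$ other than a half-plane, the integrals \eqref{eq:gamma} converge absolutely, and
\[
a_n(K)=a_n(-K)=a_n\big(\overline{\R^2\setminus K}\big)>0 .
\]

(2) There is a function $\sigma_n\ge0$ of the normal such that, for every lattice polygon $\Omega$, there are $c_n(\Omega)\in\R$ and $\delta>0$ with
\[
S_n(\Omega_L)=L\int_{\partial\Omega}\sigma_n(\mathbf n)\,ds-\sum_va_n(K_v)\log L+c_n(\Omega)+O(L^{-\delta}).
\]
\end{theorem}
\begin{proof}
The argument occupies \S\S\,\ref{sec:bonds}--\ref{sec:final} and is completed in \S\,\ref{sec:proof-main}.
\end{proof}

\begin{corollary}\label{cor:scalar}
Let $N=1$, and measure the angles $\theta_v$ of $\Omega$ in linear coordinates in which $h^\cc$ is isotropic. Then \eqref{eq:CH} holds, with a convergent constant term and with a function $a(\theta)=a(2\pi-\theta)>0$ that is the same for all lattices and all stable interactions.
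\end{corollary}
\begin{proof}
The entropy does not change if $\La$ and $\Omega$ are mapped by an area preserving linear map, or if $H$ is multiplied by a positive constant. We may therefore assume that $h^\cc(\xi)=|\xi|^2$. Then \eqref{eq:gamma} is invariant under rotations.
\end{proof}

\begin{remark}
The constant term is universal up to contributions of the individual corners; see \eqref{eq:const}. For example, if $\Omega$ and $\Omega'$ are disjoint lattice polygons, then the mutual information $S_n(\Omega_L)+S_n(\Omega'_L)-S_n(\Omega_L\cup\Omega_L')$ converges, and its limit depends on the crystal only through $h^\cc$.
\end{remark}

\subsection{Conclusions and Discussion}
The two theorems establish the area law for gapless harmonic crystals and the universal corner law in the plane. Both apply to vector displacements with anisotropic elasticity, where the continuum limit is not conformally invariant. We leave three questions open.
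\begin{enumerate}
\item We define $a_n$ by the continuum formula \eqref{eq:gamma} and do not evaluate it. In particular, we do not derive the differential equations from which the scalar corner function is computed in \cite{CH07}.
\item The corner law is proved for $0<n\le2$. For larger $n$, the representation in Lemma~\ref{lem:mix} would also involve imaginary $x$.
\item For $d\ge3$ we prove only the area law. Detecting the logarithm expected from the vertices of a polyhedron would require a more accurate version of Proposition~\ref{prop:apriori}.
\end{enumerate}

\section{Bond Estimates}\label{sec:bonds}

\subsection{Decomposition into bonds}\label{sec:bond-dec}
In this subsection $d\ge2$. Let $\chi$ be the indicator function of a finite set $A$. Since $W^{-1/2}\delta_{\ell,i}\in\ell^2$, the operators
\[
\Pi=W^{1/2}\chi W^{-1/2},\qquad T=i(\Pi-\Pi^*)
\]
are bounded and of finite rank, and $\Pi^2=\Pi$. With respect to the range of $\Pi$ and its orthogonal complement, $\Pi=\big(\begin{smallmatrix}1&Y\\0&0\end{smallmatrix}\big)$. The non-zero eigenvalues of $\Pi\Pi^*$ are those of $(W^{-1})_AW_A$, so $1+YY^*$ has the eigenvalues $\nu_j^2$. Up to zeros, the eigenvalues of $T$ are therefore $\pm(\nu_j^2-1)^{1/2}$. By \eqref{eq:F},
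\begin{equation}\label{eq:FT}
F_x(A)=\mathcal F(T),\qquad\text{where }\ \mathcal F(T):=\log|\det(1+i\tau T)| .
\end{equation}

For a bond $b=(\ell,\ell')$ with $\ell'-\ell=\pm\rho$, define a self-adjoint operator $Q_b$ by
\begin{equation}\label{eq:Qb}
\la u,Q_bv\ra=-i\Big[\big(u(\ell')-u(\ell)\big)^*\mathsf C_\rho v(\ell)-u(\ell)^*\mathsf C_\rho\big(v(\ell')-v(\ell)\big)\Big].
\end{equation}
As $[H]_{\ell\ell'}=[H]_{\ell'\ell}=-\mathsf C_\rho$, we have $i[H,\chi]=\sum_{b\in\partial A}Q_b$. Put
\[
G_t=W^{-1/2}e^{-tW},\qquad T_b=\int_0^\infty G_tQ_bG_t\,dt,\qquad T_I=\sum_{b\in I}T_b
\]
for a finite set $I$ of bonds. The operator $T_b$ does not depend on $A$, and it is covariant under lattice translations.

\begin{lemma}\label{lem:bond}
We have $\|T_b\|_1\lesssim1$ and $T=T_{\partial A}$.
\end{lemma}
\begin{proof}
The symbol of $G_t$ is bounded by $C|k|^{-1/2}e^{-ct|k|}$. Hence its convolution kernel satisfies
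\begin{equation}\label{eq:G2}
\|G_t\|_{\ell^2}\lesssim\la t\ra^{(1-d)/2},\qquad\|DG_t\|_{\ell^2}\lesssim\la t\ra^{(-1-d)/2}.
\end{equation}
Each term in \eqref{eq:Qb} contains one finite difference. Thus $\|G_tQ_bG_t\|_1\lesssim\la t\ra^{-d}$, which is integrable. Next, a direct calculation gives
\begin{equation}\label{eq:syl}
WT+TW=W^{-1/2}\,i[H,\chi]\,W^{-1/2}.
\end{equation}
Therefore $-\partial_t(e^{-tW}Te^{-tW})=G_t\,i[H,\chi]\,G_t$. Since $e^{-tW}\to0$ strongly, integration in $t$ proves the second claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:area}]
For $n\ge\frac12$ we have $f_n(\nu)\le f_{1/2}(\nu)=\operatorname{arsinh}\sqrt{\nu^2-1}\le\sqrt{\nu^2-1}$. Hence $S_n(A)\le\frac12\|T\|_1\lesssim|\partial A|$.

For the lower bound, $[H,\chi]$ has norm $\lesssim1$, rank at most $2N|\partial A|$, and $\|[H,\chi]\|_2^2\gtrsim|\partial A|$. So at least $c|\partial A|$ of its singular values exceed a fixed $c>0$. By \eqref{eq:syl} and the boundedness of $W$, $s_{2j-1}([H,\chi])\lesssim s_j(T)$. It follows that at least $c'|\partial A|$ of the $\nu_j$ exceed $1+c'$. Finally, $f_n(\nu)\ge\log\frac{\nu+1}2$ for all $n$.
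\end{proof}

\subsection{Almost orthogonality}
From now on $d=2$. We show in \S\,\ref{sec:app-kernel} that
\begin{equation}\label{eq:kernel}
|D^jG_t(\ell)|\lesssim(1+t+|\ell|)^{-3/2-j},\qquad j\ge0 .
\end{equation}
Together with \eqref{eq:G2}, this shows that the rows of $T_b$ vary slowly far from the bond. If $b$ is located at $\ell_0$ and $X=\la\ell-\ell_0\ra$, then
\begin{equation}\label{eq:rows}
\big\|D^j_\ell[T_b]_{\ell\,\cdot}\big\|_{\ell^2}\lesssim\int_0^\infty\Big((t+X)^{-5/2-j}\la t\ra^{-1/2}+(t+X)^{-3/2-j}\la t\ra^{-3/2}\Big)dt\lesssim X^{-3/2-j}.
\end{equation}

\begin{lemma}\label{lem:orth}
Fix $c>0$ and $0<q\le1$. Let $I,I'$ be sets of bonds, each located in a ball of radius $r\ge1$, with $1+\dist(I,I')\ge cr$. Then $\|T_IT_{I'}\|_q\lesssim|I|\,|I'|$. Moreover, $\|T_b\|_q\lesssim1$.
\end{lemma}
\begin{proof}
Let $U=\{\ell:1+\dist(\ell,I)\ge cr/2\}$. We claim that
\begin{equation}\label{eq:far}
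\|\one_UT_I\|_q\lesssim|I| .
\end{equation}
We use piecewise polynomial approximation, as in \cite{BS77}. Let $I$ be located in $B_r(y)$ and put $\varrho(\ell)=r+|\ell-y|$. On $U$ we have $1+\dist(\ell,I)\gtrsim\varrho(\ell)$. Fix $p$ and let $J$ be large. Cover $U\cap\{\varrho\le rJ^{2p}\}$ by $O(J^2\log J)$ lattice boxes, each of which is a single site or has side $\lesssim\varrho/J$. On each box that is not a single site, replace $\ell\mapsto[T_I]_{\ell\,\cdot}$ by its discrete Taylor polynomial of degree less than $p$. Replace the rows with $\varrho>rJ^{2p}$ by zero.

This approximates $\one_UT_I$ by an operator of rank $O(J^2\log J)$. By \eqref{eq:rows}, the squared Hilbert--Schmidt norm of the error is
\[
\lesssim|I|^2\Big(J^{-2p}\sum_\ell\varrho(\ell)^{-3}+\sum_{\varrho(\ell)>rJ^{2p}}\varrho(\ell)^{-3}\Big)\lesssim|I|^2J^{-2p}.
\]
As $p$ is arbitrary, $s_j(\one_UT_I)/|I|$ decays faster than any power of $j$, uniformly in $I$. This proves \eqref{eq:far}. For a single bond we can take $r=c=1$, so that $U=\La$.

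Define $U'$ from $I'$ in the same way. Then $U\cup U'=\La$, and
\[
T_IT_{I'}=(\one_UT_I)^*T_{I'}+T_I\one_{\La\setminus U}\,\one_{U'}T_{I'}.
\]
The lemma follows from \eqref{eq:far}, since $\|T_I\|\lesssim|I|$ and $\|T_{I'}\|\lesssim|I'|$.
\end{proof}

\subsection{A bound with weak dependence on $x$}
The next estimate is too crude to detect a logarithm. Its value lies in the fact that it loses only an arbitrarily small power of $\tau$.

\begin{proposition}\label{prop:apriori}
There is a function $\sigma^x$ of the normal such that, for every lattice polygon $\Omega$ and every $\epsilon>0$,
\[
0\le\sigma^x(\mathbf n)\lesssim\tau^\epsilon\qquad\text{and}\qquad\Big|F_x(\Omega_L)-L\int_{\partial\Omega}\sigma^x(\mathbf n)\,ds\Big|\lesssim(\tau L)^\epsilon .
\]
\end{proposition}
\begin{proof}
{\it Step 1: Approximate additivity.} For self-adjoint trace class operators $T_1,T_2$,
\[
(1+i\tau T_1)(1+i\tau T_2)=1+i\tau(T_1+T_2)-\tau^2T_1T_2 .
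\]
Both the left-hand side and $1+i\tau(T_1+T_2)$ have inverses of norm at most one. So the ratio of their determinants, taken in either order, has modulus at most $\prod_j(1+\tau^2s_j(T_1T_2))$. Using $\log(1+s)\le s^q/q$ and induction, we obtain for finite families
\begin{equation}\label{eq:add}
\Big|\mathcal F\Big(\sum_jT_j\Big)-\sum_j\mathcal F(T_j)\Big|\le\frac{\tau^{2q}}q\sum_{j<j'}\|T_jT_{j'}\|_q^q .
\end{equation}
Similarly, $0\le\mathcal F(T_1)\le\tau^q\|T_1\|_q^q/q$.

{\it Step 2: A straight edge.} Let $t$ be a primitive lattice vector and $P$ the closed half-plane to the left of $\R t$. Let $I_j$ consist of the bonds $(\ell,\ell')\in\partial(P\cap\La)$ with $0\le\ell\cdot t<j|t|^2$, and put $g(j)=\mathcal F(T_{I_j})$.

Sort the bonds of $I_j$ by the nearer endpoint of $[0,jt]$ and by the dyadic order of their distance from it. This gives $O(\log2j)$ groups. Now $I_{j+j'}$ is the disjoint union of $I_j$ and $I_{j'}+jt$. Any group of the first set and any group of the second satisfy the hypothesis of Lemma~\ref{lem:orth}. Hence \eqref{eq:add}, with $q$ small, gives
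\[
|g(j+j')-g(j)-g(j')|\lesssim\tau^{2q}(j+j')^{2q}\log^2(j+j')\lesssim(\tau(j+j'))^\epsilon .
\]
We may assume that $\epsilon<1$. Then $\bar g(j)=\lim_{i\to\infty}2^{-i}g(2^ij)$ exists, is additive in $j$, and satisfies $|g(j)-\bar g(j)|\lesssim(\tau j)^\epsilon$. For the outer normal $\mathbf n$ of $P$ put $\sigma^x(\mathbf n)=\bar g(1)/|t|$. Its bounds follow from $g\ge0$ and $g(1)\lesssim\tau^\epsilon$.

{\it Step 3: The polygon.} By Lemma~\ref{lem:bond}, the operator $T$ of $\Omega_L$ is a sum of two kinds of terms. Each edge of $L\Omega$ contributes a translate of the corresponding $T_{I_j}$. In addition there are boundedly many terms $\pm T_b$, with $b$ at bounded distance from a vertex. Two distinct edges either meet at a fixed angle or are at distance $\gtrsim L$. So Lemma~\ref{lem:orth} again applies to any two groups, or single bonds, taken from different terms. The claim follows from \eqref{eq:FT}, \eqref{eq:add} and Step~2.
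\end{proof}

\section{Locality Estimates for the Site Terms}\label{sec:locality}

For finite $A$ let $F_{x,m}(A)=\log\det(V_m^*V_m)_A$. The matrix entries converge as $m\to0$ by dominated convergence, so $F_{x,m}(A)\to F_x(A)$.

\begin{lemma}\label{lem:sum}
For finite $A$,
\[
m\partial_mF_{x,m}(A)=\sum_{\ell\in\La}E_m(A,\ell)=:E_m(A).
\]
For arbitrary $A$ we have $E_m(\La\setminus A,\ell)=E_m(A,\ell)$. In particular, $E_m(\La,\ell)=E_m(\emptyset,\ell)=0$.
\end{lemma}
\begin{proof}
We drop the index $m$. Since $M^{1/2}\mathsf ZM^{1/2}=\mathsf Z$,
\[
m\partial_m(V^*V)=\tau\diag(-\lambda^2w^{-1},\lambda^2w)=\tau V^*\mathsf Z\lambda^2V .
\]
Also $p_A=V\big((V^*V)_A\big)^{-1}V^*$. So the derivative of the log-determinant is $\tau\Tr(\mathsf Z\lambda p_A\lambda)$.

Let $\mathsf J=\big(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\big)$. Then $\mathsf JV\mathsf J^{-1}=(V^*)^{-1}$. The orthogonal complement of $V\ell^2(A)$ is therefore $(V^*)^{-1}\ell^2(\La\setminus A)=\mathsf JV\ell^2(\La\setminus A)$, which means that $p_{\La\setminus A}=\mathsf J^{-1}(1-p_A)\mathsf J$. The second claim follows because $\mathsf J$ commutes with $\lambda$, $\mathsf{JZJ}^{-1}=-\mathsf Z$ and $\Tr[\mathsf Z\lambda^2]_{\ell\ell}=0$.
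\end{proof}

\begin{lemma}\label{lem:loc}
If $A,A'\subset\La$ agree in $B_R(\ell)$, then for every $p$
\[
|E_m(A,\ell)-E_m(A',\ell)|\lt m^{-2}\la mR\ra^{-p}.
\]
\end{lemma}
\begin{proof}
The matrix $w_m^2$ is comparable to $(|k|+m)^2$, and $|\partial^\beta w_m^2|\lesssim(|k|+m)^2m^{-|\beta|}$. Real powers are smooth homogeneous functions of a positive matrix, so $|\partial^\beta w_m^s|\lesssim(|k|+m)^sm^{-|\beta|}$ for each real $s$. Consequently
\begin{equation}\label{eq:symbols}
|(\partial^\beta V)V^{-1}|+|\partial^\beta\lambda|+m^{1/2}|\partial^\beta V^{\pm1}|\lt m^{-|\beta|}.
\end{equation}

For $\zeta\in\R^2$, let $Y^\zeta$ be the conjugate of an operator $Y$ by the multiplication operator $e^{i\zeta\cdot\ell}$. This conjugation shifts symbols by $\zeta$, and the multiplication preserves $\ell^2(A)$. Thus $p_A^\zeta$ is the orthogonal projection onto the image of $\operatorname{ran}p_A$ under $U=V^\zeta V^{-1}$, that is,
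\[
p_A^\zeta=Up_A\,(p_AU^*Up_A)^{-1}p_AU^* ,
\]
with the inverse taken on $\operatorname{ran}p_A$. At $\zeta=0$ we have $U=1$. By \eqref{eq:symbols}, the $\zeta$-derivatives of order $\beta$ of $p_A^\zeta$ at $0$ have norm $\lt m^{-|\beta|}$. Those of $(V^{-1}p_A\lambda)^\zeta$ then have norm $\lt m^{-1/2-|\beta|}$. For $u=V^{-1}p_A\lambda\delta_{\ell,i}\in\ell^2(A)$ this says that $\|(\cdot-\ell)^\beta u\|\lt m^{-1/2-|\beta|}$. Hence
\[
\|u\|_{\ell^2(\La\setminus B_R(\ell))}\lt m^{-1/2}\la mR\ra^{-p}.
\]

By comparing both sets with $A\cap A'$ we may assume that $A'\subset A$. Then $p_{A'}=p_{A'}p_A$, and
\[
\|p_A\lambda\delta_{\ell,i}\|^2-\|p_{A'}\lambda\delta_{\ell,i}\|^2=\dist\big(Vu,V\ell^2(A')\big)^2\le\|V\|^2\,\|u\|_{\ell^2(A\setminus A')}^2\lt m^{-2}\la mR\ra^{-p}.\qedhere
\]
\end{proof}

The prefactor $m^{-2}$ is not sharp. This will not matter, because its exponent does not depend on $p$.

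We can now renormalise. For $K\subset\R^2$ we abbreviate $E_m(K,\ell)=E_m(K\cap\La,\ell)$. Orient $\partial\Omega$ so that $\Omega$ lies to its left. For an edge $e$ from $v_e$ to $v_e+t_e$, let $P_e$ be the closed half-plane to the left of $\R t_e$. For a wedge $K$, number the rays so that $K$ lies to the left of $t_1$. Define
\begin{align*}
\alpha(m)&=\sum_e\ \sum_{0\le\ell\cdot t_e<|t_e|^2}E_m(P_e,\ell),\\
d_m(K,\ell)&=E_m(K,\ell)-\one_{\ell\cdot t_1\ge0}\,E_m(P_1,\ell)-\one_{\ell\cdot t_2>0}\,E_m(P_2,\ell),\qquad\gamma(m,K)=\sum_{\ell\in\La}d_m(K,\ell).
\end{align*}

\begin{proposition}\label{prop:edges}
For every half-plane $P$, every wedge $K$ and every $p$,
\begin{equation}\label{eq:decay}
|E_m(P,\ell)|\lt m^{-2}\la m\dist(\ell,\partial P)\ra^{-p},\qquad|d_m(K,\ell)|\lt m^{-2}\la m\ell\ra^{-p}.
\end{equation}
If $mL\ge1$, then
\begin{equation}\label{eq:large}
\Big|E_m(\Omega_L)-L\alpha(m)-\sum_v\gamma(m,K_v)\Big|\lt m^{-4}(mL)^{-p}.
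\end{equation}
\end{proposition}
\begin{proof}
Comparison with $\emptyset$ or $\La$ in Lemma~\ref{lem:loc} shows that the site terms of any set decay with the distance from its boundary. This gives the first bound. It also shows that each subtracted term in $d_m$ decays with the distance from its own ray. If $\ell$ is at distance at least $c|\ell|$ from both rays, all three terms therefore satisfy the second bound. Otherwise, for $c$ small, $\ell$ is close to exactly one ray $j$, the corresponding indicator equals one, and $K$ agrees with $P_j$ in $B_{c|\ell|}(\ell)$. Then Lemma~\ref{lem:loc} applies to $E_m(K,\ell)-E_m(P_j,\ell)$.

For \eqref{eq:large}, consider
\[
f(\ell)=E_m(\Omega_L,\ell)-\sum_e\one_{0\le(\ell-Lv_e)\cdot t_e<L|t_e|^2}\,E_m(P_e,\ell-Lv_e).
\]
By periodicity along the edges, $\sum_\ell f(\ell)=E_m(\Omega_L)-L\alpha(m)$. The argument just given shows that $|f(\ell)|\lt m^{-2}\la m\min_v|\ell-Lv|\ra^{-p}$. In $B_{cL}(Lv)$, with $c$ small, Lemma~\ref{lem:loc} gives
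\[
|f(\ell)-d_m(K_v,\ell-Lv)|\lt m^{-2}(mL)^{-p}.
\]
We sum this over the balls, use the decay of $f$ and $d_m$ outside them, and rename $p$.
\end{proof}

Length scales much larger than $L$ contribute very little.

\begin{lemma}\label{lem:small}
If $mL\le1$, then $|E_m(\Omega_L)|\lt mL$.
\end{lemma}
\begin{proof}
Let $A=\Omega_L$, $u=(u^-,u^+)\in\ell^2(A;\C^{2N})$ and $|k|\le m$. Choose $\theta\in C_c^\infty(\R^2)$ equal to one on $\Omega$, and put $f(\ell)=\theta(\ell/L)e^{ik\cdot\ell}$. The components of $\hat u^\pm(k)$ are the inner products of $f$ with those of $u^\pm$. We have $|\hat f(k')|\lesssim L^2\la Lk'\ra^{-4}$ and $|k'|\lesssim w_m(k')\lesssim|k'|+L^{-1}$. By Cauchy--Schwarz,
\[
|\hat u^-(k)|^2\lesssim L\,\|w_m^{-1/2}u^-\|^2,\qquad|\hat u^+(k)|^2\lesssim L^3\,\|w_m^{1/2}u^+\|^2 .
\]
Since $w_m(k)$ is comparable to $m$, the linear map $V_mu\mapsto V_m(k)\hat u(k)\in\C^{2N}$ has squared norm $\lt L/m+mL^3\lesssim L/m$. The same bound holds for its squared Hilbert--Schmidt norm. As $\lambda_m$ is bounded and supported in $B_m$, integration in $k$ gives $|E_m(A)|\le\tau\|\lambda_mp_A\|_2^2\lt m^2L/m$.
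\end{proof}

\section{Continuum Limit and Expansion of the Determinants}\label{sec:limit}

\subsection{Convergence of the site terms}
It is essential that the exponent of $m$ in the next lemma does not depend on $x$. We obtain it from the variational characterisation of $p_A$, by moving test functions into the interior. A similar use of inward translations appears in \cite{Sav98}.

\begin{lemma}\label{lem:conv}
Let $K=r\Omega$ with $r>0$, or let $K$ be a wedge and $r=1$. Let $A\subset\La$ satisfy $m\La\cap\operatorname{int}K\subset mA\subset K$. There is an absolute constant $C_1$ such that, for all $\ell$ and uniformly in $r$,
\[
|m^{-2}E_m(A,\ell)-E^\cc(K,m\ell)|\lt(1+1/r)^{C_1}m^{1/3}.
\]
\end{lemma}
\begin{proof}
{\it Step 1: Variational formulas.} Norms in $\xi$ refer to the measure $d\xi/(2\pi)^2$. Fix $i$, and let $g$ be the Fourier transform of $\lambda^\cc\delta_{m\ell,i}$. It is supported in $B_1$, and
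\[
q^\cc:=\|p^\cc_K\lambda^\cc\delta_{m\ell,i}\|=\sup\big\{|\la g,V^\cc\hat v\ra|:\ \supp v\subset K,\ \|V^\cc\hat v\|_{L^2(\R^2)}\le1\big\}.
\]
Let $\widetilde V=V[m^{-1}w_m(m\,\cdot)]$. It differs from $V_m(m\,\cdot)$ by a constant diagonal factor on the right, and such a factor preserves $\ell^2(A)$. We identify $u\in\ell^2(A)$ with the measure $\sum_{\ell'}u(\ell')\delta_{m\ell'}$. Since $m^{-2}h(m\xi)=h^\cc(\xi)+O(m|\xi|^3)$, we have $\lambda_m(m\,\cdot)=\lambda^\cc+O(m)$ on $B_1$. Hence
\[
q:=m^{-1}\|p_A\lambda_m\delta_{\ell,i}\|=\sup\big\{|\la g,\widetilde V\hat u\ra|:\ u\in\ell^2(A),\ \|\widetilde V\hat u\|_{L^2(\B/m)}\le1\big\}+O(m).
\]
Put $s=m^{1/3}$ and $\Theta=C\tau^C(1+1/r)^{C_1}$ with $C$ and $C_1$ large. Both $q$ and $q^\cc$ are $\lesssim1$. It therefore suffices to prove $|q-q^\cc|\lesssim\Theta s$, and we may assume that $\Theta s\le1$. The expansion of $h$ also gives
\begin{equation}\label{eq:close}
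|\widetilde V(V^\cc)^{-1}-1|+|V^\cc\widetilde V^{-1}-1|\lt s\qquad\text{for }|\xi|\le s^{-2}.
\end{equation}

{\it Step 2: Smoothing.} Let $\omega_s=s^{-2}\omega(\cdot/s)$, where $\omega$ is a smooth probability density supported in $B_1$. For every $p$,
\begin{equation}\label{eq:moll}
|\hat\omega_s|\le1,\qquad|\hat\omega_s-1|\lesssim s\ \text{ on }B_1,\qquad|\hat\omega_s(\xi)|\lesssim|\xi|^{-p}\ \text{ for }|\xi|>s^{-2}.
\end{equation}
The last bound holds because $s|\xi|\ge|\xi|^{1/2}$ in that region. The symbols $V^\cc$, $\widetilde V$ and their inverses are $\lt\la\xi\ra^{1/2}$. So, after smoothing, the frequencies $|\xi|>s^{-2}$ contribute $\lt m$ to all the norms below, even after summation over the periods of $\hat u$.

{\it Step 3: Moving inwards.} There is a smooth bounded vector field $X$ whose flow $\Phi_s$ satisfies
\begin{equation}\label{eq:inward}
\Phi_s(K+B_s)\subset K,\qquad\Phi_s(K)+B_s\subset\operatorname{int}K\qquad\text{for }0<s\le cr .
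\end{equation}
For a wedge, take a large constant vector along the bisector. For $\Omega$, take a large multiple of a compactly supported field that points strictly inwards on each closed edge. For $r\Omega$, use $X(\cdot/r)$.

Let $v_s=v\circ\Phi_s^{-1}$ and $z_s=V^\cc v_s$. Then
\[
\partial_sz_s=-X\cdot\nabla z_s-[V^\cc,X\cdot\nabla](V^\cc)^{-1}z_s .
\]
The symbols $(w^\cc)^{\pm1/2}$ are smooth and of order $\pm\frac12$, and $X\cdot\nabla$ is scalar. By \eqref{eq:V}, the last operator is therefore pseudodifferential of order zero. Its $L^2$ norm is controlled by a power of $\tau$ and a fixed number of derivatives of $X$ \cite[\S\,18.1]{Hor85}, and so it is at most $\Theta$. The operator $X\cdot\nabla$ is antisymmetric up to $\operatorname{div}X$. Gronwall's inequality, and an integration by parts against $\lambda^\cc\delta_{m\ell,i}\in H^1$, give
\begin{equation}\label{eq:flow}
\|V^\cc\hat v_s\|\le(1+C\Theta s)\|V^\cc\hat v\|,\qquad|\la g,V^\cc(\hat v_s-\hat v)\ra|\lesssim\Theta s\,\|V^\cc\hat v\| .
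\end{equation}
These bounds hold first for smooth $v$, and then in general by density.

{\it Step 4: Comparison.} Let $u$ be admissible for $q$. By \eqref{eq:inward}, $v=(\omega_s*u)\circ\Phi_s^{-1}$ is supported in $K$. By \eqref{eq:close}, \eqref{eq:moll} and \eqref{eq:flow},
\[
\|V^\cc\hat v\|\le1+O(\Theta s),\qquad\la g,V^\cc\hat v\ra=\la g,\widetilde V\hat u\ra+O(\Theta s).
\]
Thus $q\le q^\cc+O(\Theta s)$.

Conversely, let $v$ be admissible for $q^\cc$. Then $v'=\omega_s*v_s$ is smooth and supported in $\operatorname{int}K$, so $u(\ell')=m^2v'(m\ell')$ belongs to $\ell^2(A)$. By Poisson summation, $\hat u$ is the periodisation of $\hat v'$. By Step~2, $\widetilde V\hat u$ differs from $\one_{|\xi|\le s^{-2}}\widetilde V\hat v'$ by $\lt m$ in $L^2(\B/m)$. The same three estimates now give $q^\cc\le q+O(\Theta s)$.
\end{proof}

\begin{corollary}\label{cor:sums}
The integral defining $\gamma_x(K)$ converges absolutely, as do
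\[
\alpha^\cc=\sum_e\int_{0\le y\cdot t_e<|t_e|^2}E^\cc(P_e,y)\,dy\qquad\text{and}\qquad\mathcal E(r)=\int_{\R^2}E^\cc(r\Omega,y)\,dy .
\]
We have $\gamma_x(K)=\gamma_x(-K)=\gamma_x(\overline{\R^2\setminus K})$, $|\gamma_x(K)|+|\alpha^\cc|\lt1$, and
\begin{equation}\label{eq:coef}
|\gamma(m,K)-\gamma_x(K)|+|m^{-1}\alpha(m)-\alpha^\cc|\lt m^{1/6}.
\end{equation}
Moreover, for all sufficiently small $\eta>0$ and all large $L$, both independently of $x$,
\begin{equation}\label{eq:middle}
|E_m(\Omega_L)-\mathcal E(mL)|\lt L^{-1/8}\qquad\text{if }L^{-\eta}\le mL\le L^\eta .
\end{equation}
\end{corollary}
\begin{proof}
The map $y\mapsto\lambda^\cc\delta_{y,i}\in L^2$ is bounded and Lipschitz. Hence so is $E^\cc(K,\cdot)$, with constants $\lesssim\tau$. Suppose that $K$ and $K'$ agree in $B_R(y)$, and that each is a wedge, $r\Omega$, $\emptyset$ or $\R^2$. For large $R$, apply Lemmas~\ref{lem:loc} and~\ref{lem:conv} with an auxiliary mass $m'$, at a site $\ell$ with $|m'\ell-y|\lesssim m'$. This gives
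\[
|E^\cc(K,y)-E^\cc(K',y)|\lt(1+1/r)^{C_1}(m')^{1/3}+(m')^{-4}R^{-13p}.
\]
With $m'=R^{-3p}$ the right-hand side is $\lesssim(1+1/r)^{C_1}R^{-p}$. So the continuum site terms are local too. As in the proof of \eqref{eq:decay}, the three integrands decay faster than any power.

Truncate the sums and integrals to $|m\ell|\le m^{-1/12}$ and $|y|\le m^{-1/12}$. The omitted parts are smaller than any power of $m$. For $\gamma$, the remaining terms contribute an error $\lt m^{1/3}m^{-2/12}$ by Lemma~\ref{lem:conv}, and the Riemann sum of the piecewise Lipschitz integrand causes a smaller one. For $\alpha$ the argument is the same, with a one-dimensional Riemann sum, since $E^\cc(P_e,\cdot)$ is constant along $t_e$. This proves \eqref{eq:coef}.

In the range of \eqref{eq:middle}, with $\eta<1/13$, the set $mL\Omega$ lies within half the truncation radius for large $L$. The same argument gives an error $\lt L^{C_1\eta}m^{1/6}$, which is at most $L^{-1/8}$ for small $\eta$.

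Finally, the continuum symbols are even, so $\gamma_x(-K)=\gamma_x(K)$. Apply Lemma~\ref{lem:conv} to $A=K\cap\La$ and to $\La\setminus A$. With Lemma~\ref{lem:sum}, this shows that $E^\cc(K,\cdot)=E^\cc(\overline{\R^2\setminus K},\cdot)$ for all wedges, including half-planes. The last symmetry follows.
\end{proof}

\subsection{Integration over the scales}

\begin{proposition}\label{prop:det}
For every lattice polygon $\Omega$ there are $\eta>0$ and $L_0$, independent of $x$, and numbers $c_x(\Omega)$, such that for $L\ge L_0$
\[
\Big|F_x(\Omega_L)-L\int_{\partial\Omega}\sigma^x(\mathbf n)\,ds+\sum_v\gamma_x(K_v)\log L-c_x(\Omega)\Big|\lt L^{-\eta}.
\]
\end{proposition}
\begin{proof}
Write $\Gamma(m)=\sum_v\gamma(m,K_v)$ and $\Gamma^\cc=\sum_v\gamma_x(K_v)$. Fix $\eta\le1/50$ as in \eqref{eq:middle}. By Lemma~\ref{lem:sum},
\begin{equation}\label{eq:ftc}
F_x(\Omega_L)=F_{x,m_*}(\Omega_L)-\int_0^{m_*}E_m(\Omega_L)\,\frac{dm}m .
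\end{equation}

{\it Step 1: The lattice scale.} Multiplying $w$ by a positive constant does not change $\det(V[w]^*V[w])_A$. Choose $C$ with $Cw_{m_*}\ge2$ and consider the smooth symbols $w_{(t)}=(Cw_{m_*})^t$, $0\le t\le1$. At $t=0$ the determinant equals one. We have $\partial_tw_{(t)}=\lambda^2w_{(t)}$ with the smooth symbol $\lambda=(\log Cw_{m_*})^{1/2}$, and \eqref{eq:symbols} holds with $m=1$. So Lemma~\ref{lem:sum}, Lemma~\ref{lem:loc} and Proposition~\ref{prop:edges} apply to this family. Integrating in $t$, we see that $F_{x,m_*}(\Omega_L)$ is a multiple of $L$, plus a sum of terms that each depend on one $K_v$, plus an error $\lt L^{-1}$.

{\it Step 2: The continuum term.} Set $\widetilde{\mathcal E}(r)=\mathcal E(r)-\alpha^\cc r-\Gamma^\cc\one_{r>1}$. For bounded $r$, let $L\to\infty$ with $m=r/L$ in \eqref{eq:middle}. Use Lemma~\ref{lem:small} if $r\le1$, and note that $|\mathcal E(r)|\lt1$ on compact subsets of $(0,\infty)$. For large $r$, take $L=\lceil r^{1/\eta}\rceil$ and $m=r/L$, and combine \eqref{eq:large}, \eqref{eq:coef} and \eqref{eq:middle}. Altogether,
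\begin{equation}\label{eq:Etilde}
|\widetilde{\mathcal E}(r)|\lt\min(r,r^{-1}).
\end{equation}

{\it Step 3: Matching.} Define $\Delta(m)$ by
\[
E_m(\Omega_L)=L\alpha(m)+\big(\Gamma(m)-\Gamma^\cc\big)+\Gamma^\cc\one_{mL>1}+\widetilde{\mathcal E}(mL)+\Delta(m).
\]
If $mL\ge L^\eta$, then $|\Delta|\lt(mL)^{-1}$ by \eqref{eq:large} with $p$ large and \eqref{eq:Etilde}. If $L^{-\eta}\le mL\le L^\eta$, then
\[
\Delta=\big(E_m(\Omega_L)-\mathcal E(mL)\big)-L\big(\alpha(m)-m\alpha^\cc\big)-\big(\Gamma(m)-\Gamma^\cc\big),
\]
so $|\Delta|\lt L^{-1/8}$ by \eqref{eq:coef} and \eqref{eq:middle}. If $mL\le L^{-\eta}$, then $|\Delta|\lt mL+m^{1/6}$ by Lemma~\ref{lem:small}, \eqref{eq:coef} and \eqref{eq:Etilde}. Hence $\int_0^{m_*}|\Delta|\,dm/m\lt L^{-\eta}$.

Insert this decomposition into \eqref{eq:ftc}. The first two terms are integrable by \eqref{eq:coef}, and the third contributes $-\Gamma^\cc\log(m_*L)$. We obtain the stated expansion, with some coefficient of $L$ and with
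\begin{equation}\label{eq:const}
c_x(\Omega)=\sum_v\tilde c_x(K_v)-\int_0^\infty\widetilde{\mathcal E}(r)\,\frac{dr}r .
\end{equation}
Here $\tilde c_x(K)$ depends on the crystal and on the wedge, while the integral depends only on $x$, $\Omega$ and $h^\cc$. Proposition~\ref{prop:apriori} identifies the coefficient of $L$.
\end{proof}

\section{The Corner Law}\label{sec:final}

\subsection{Positivity of the corner function}
Strong subadditivity was used in \cite{HT07} to argue that corner functions are non-negative. We prove a strict inequality by showing that every length scale makes a definite contribution.

Fix $x$. For disjoint finite sets $U,U',Z$ put
\[
I(U:U'|Z)=F_x(U\cup Z)+F_x(U'\cup Z)-F_x(Z)-F_x(U\cup U'\cup Z).
\]
Let $Y$ be the Schur complement of the $Z$-block in $(\Sigma_x)_{U\cup U'\cup Z}$, and let $\mathcal C=Y_{UU}^{-1/2}Y_{UU'}Y_{U'U'}^{-1/2}$. Then $I=-\log\det(1-\mathcal{CC}^*)\ge\|\mathcal C\|^2$. In particular, for non-zero $f\in\ell^2(U)$ and $g\in\ell^2(U')$,
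\begin{equation}\label{eq:cmi}
I(U:U'|Z)\ge\frac{|\la f,\Sigma_x\tilde g\ra|^2}{\la f,\Sigma_xf\ra\la g,\Sigma_xg\ra},
\end{equation}
where $\tilde g$ is $g$ minus its $\Sigma_x$-orthogonal projection onto $\ell^2(Z)$. By definition,
\[
I(U_1\cup U_2:U'|Z)=I(U_1:U'|Z)+I(U_2:U'|Z\cup U_1).
\]
Since $I$ is symmetric and non-negative, it is increasing in $U$ and $U'$, and
\begin{equation}\label{eq:chain}
I(U_1\cup U_2:U_1'\cup U_2'|Z)\ge I(U_1:U_1'|Z)+I(U_2:U_2'|Z\cup U_1\cup U_1').
\end{equation}

\begin{lemma}\label{lem:anti}
Let $O,O'$ be disjoint open discs. There are $c,R_0>0$, depending on $x$, such that
\[
I(RO\cap\La:RO'\cap\La\,|\,Z)\ge c
\]
for all $R\ge R_0$ and all finite $Z\subset\La$ that are disjoint from $RO\cup RO'$.
\end{lemma}
\begin{proof}
Suppose that $I\to0$ along a sequence $R\to\infty$ and sets $Z$. Put $\varepsilon=1/R$ and identify lattice functions with measures on $\varepsilon\La$, as in Lemma~\ref{lem:conv}. After a rescaling of the two components, which does not affect $I$, the quadratic form of $\Sigma_x$ becomes $\|V_\varepsilon\hat u\|^2_{L^2(\B/\varepsilon)}$ with $V_\varepsilon=V[\varepsilon^{-1}h(\varepsilon\,\cdot)^{1/2}]$. Let $w_0=(h^\cc)^{1/2}$ and $V_0=V[w_0]$.

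For $f\in C_c^\infty(\R^2;\C^{2N})$ let $f_\varepsilon=\varepsilon^2\sum_\ell f(\varepsilon\ell)\delta_{\varepsilon\ell}$. Poisson summation and dominated convergence show that, strongly in $L^2$,
\[
\one_{\B/\varepsilon}V_\varepsilon\hat f_\varepsilon\to V_0\hat f,\qquad\one_{\B/\varepsilon}(V_\varepsilon^*)^{-1}\hat f_\varepsilon\to(V_0^*)^{-1}\hat f .
\]
Here we use that $|\xi|^{-1/2}$ is locally square integrable in the plane.

Fix $g=(g^-,g^+)\in C_c^\infty(O')$ with $g^+\ne0$, and form $\tilde g_\varepsilon$ from $g_\varepsilon$ as in \eqref{eq:cmi}. Its energy is at most that of $g_\varepsilon$. Along a subsequence, $\one_{\B/\varepsilon}V_\varepsilon\widehat{\tilde g_\varepsilon}$ therefore converges weakly in $L^2$ to a limit $V_0\hat v$, and $\tilde g_\varepsilon\to v$ as distributions. So $v=0$ in $O$ and $v=g$ in $O'$. By \eqref{eq:cmi}, $V_0^*V_0v=0$ in $O$. The second component of this equation reads $xv^-+w_0v^+=0$. Hence both $v^+$ and $w_0v^+$ vanish in $O$.

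This forces $v^+=0$, by the antilocality of square roots of elliptic operators \cite{SG65}. We recall the argument. After mollifying, we may assume that $\hat v^+$ and all its moments are integrable, at the cost of shrinking $O$. Then $u(t)=e^{-tw_0}v^+$ is smooth for $t\ge0$. It solves the constant coefficient elliptic system $\partial_t^2u=h^\cc(-i\nabla)u$, and its Cauchy data vanish on $O$. Its extension by zero to $\{t<0\}\times O$ is again a solution, and is therefore real analytic. Thus $u\equiv0$, which contradicts $v^+=g^+$ in $O'$.
\end{proof}

\begin{proposition}\label{prop:pos}
For every $x\in[0,1)$ and every lattice wedge $K$ other than a half-plane, $\gamma_x(K)>0$.
\end{proposition}
\begin{proof}
By Corollary~\ref{cor:sums} we may assume that $K$ is convex. In coordinates with basis $t_1,t_2\in\La$, consider the lattice polygons
\[
\Omega^0=[0,1]^2,\qquad\Omega^1=[-1,1]\times[0,1],\qquad\Omega^2=[0,1]\times[-1,1],\qquad\Omega^3=\Omega^1\cup\Omega^2 .
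\]
Note that $\Omega^0=\Omega^1\cap\Omega^2$. Apply Proposition~\ref{prop:det} to each of them. In
\[
I_L:=I\big(\Omega^1_L\setminus\Omega^0_L:\Omega^2_L\setminus\Omega^0_L\,\big|\,\Omega^0_L\big)=F_x(\Omega_L^1)+F_x(\Omega_L^2)-F_x(\Omega_L^0)-F_x(\Omega_L^3)
\]
all edge terms cancel, and so do all corner terms except those at the origin. There $\Omega^0$ has the wedge $K$ and $\Omega^3$ has the wedge $\overline{\R^2\setminus(-K)}$. By the symmetries in Corollary~\ref{cor:sums},
\begin{equation}\label{eq:IL}
I_L=2\gamma_x(K)\log L+O(1).
\end{equation}

Choose a disc $O\subset(-1,0)\times(0,1)$ so small that the dilates $2^jO$ are pairwise disjoint, and let $O'=-O$. For $R_0\le2^j\le L$, the discs $2^jO$ and $2^jO'$ lie in $L\Omega^1\setminus L\Omega^0$ and $L\Omega^2\setminus L\Omega^0$, respectively. Monotonicity, repeated use of \eqref{eq:chain}, and Lemma~\ref{lem:anti} give $I_L\ge c\log_2(L/R_0)-c$. Comparison with \eqref{eq:IL} proves the claim.
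\end{proof}

\subsection{Averaging over $x$}\label{sec:proof-main}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $\Gamma_x=\sum_v\gamma_x(K_v)$, and let $r_x(L)$ be the expression inside the modulus in Proposition~\ref{prop:det}. That proposition and Proposition~\ref{prop:apriori} give, for some $C_2\ge2$ and every $\epsilon>0$,
\begin{equation}\label{eq:two}
|r_x(L)|\lesssim\tau^{C_2}L^{-\eta},\qquad|r_x(L)-\Gamma_x\log L+c_x(\Omega)|\lesssim(\tau L)^\epsilon .
\end{equation}
Apply both bounds at $L_1=L_0+\lceil\tau^{C_2/\eta}\rceil$ and at $2L_1$, where $|r_x|\lesssim1$. Subtraction isolates $\Gamma_x$, and then $c_x(\Omega)$ is bounded as well. Since $\epsilon$ is arbitrary, we obtain
\begin{equation}\label{eq:coefbound}
|\Gamma_x|+|c_x(\Omega)|\lesssim\tau^\epsilon\qquad\text{for every }\epsilon>0 .
\end{equation}
Returning to \eqref{eq:two}, we find $|r_x(L)|\lesssim(\tau L)^\epsilon$. Interpolate between the two bounds on $r_x$ with weight $\theta=n/C_2$, and take $\epsilon<\min(n/2,\eta\theta/2)$. This yields
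\begin{equation}\label{eq:rem}
|r_x(L)|\lesssim\tau^{3n/2}L^{-\eta\theta/2}.
\end{equation}

The coefficients $\sigma^x$, $\gamma_x(K)$ and $c_x(\Omega)$ are pointwise limits of continuous functions of $x$, and so they are measurable; for $\gamma_x(K)$ this follows from \eqref{eq:IL}. Every lattice wedge other than a half-plane occurs in some lattice polygon. By Proposition~\ref{prop:pos} and \eqref{eq:coefbound}, $0<\gamma_x(K)\lesssim\tau^\epsilon$. Together with Lemma~\ref{lem:mix} and Corollary~\ref{cor:sums}, this proves (1).

For (2), integrate the expansion of Proposition~\ref{prop:det} against $\frac12\mu_n$. By Proposition~\ref{prop:apriori}, \eqref{eq:coefbound} and \eqref{eq:rem}, each term is integrable. The claim follows with
\[
\sigma_n=\frac12\int\sigma^x\,d\mu_n,\qquad c_n(\Omega)=\frac12\int c_x(\Omega)\,d\mu_n,\qquad\delta=\frac{\eta\theta}2 .\qedhere
\]
\end{proof}

\section{Appendix}\label{sec:appendix}

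\subsection{Proof of Lemma~\ref{lem:mix}}\label{sec:app-mix}
By \eqref{eq:F} we have to show that
\begin{equation}\label{eq:rep}
f_n(\nu)=\frac12\int\log\frac{\nu^2-x^2}{1-x^2}\,d\mu_n(x)\qquad\text{for }\nu\ge1 .
\end{equation}
For $n=1$ this is an elementary integral, and for $n=2$ it reads $f_2(\nu)=\log\nu$. For the remaining $n\in(0,2)$ define
\[
\mu_n([x,1))=\frac2{\pi(n-1)}\arg\Big(1+e^{i\pi(n-1)}\Big(\frac{1-x}{1+x}\Big)^n\Big).
\]
The right-hand side decreases continuously from $1$ at $x=0$ to $0$ at $x=1$, and it is $O((1-x)^n)=O(\tau^{-2n})$. So $\mu_n$ is a probability measure with the stated moments.

Put $z=(\nu-1)/(\nu+1)$. In the quadrant $\operatorname{Re}\nu>0$, $\operatorname{Im}\nu>0$ we have $|z|<1$ and $\operatorname{Im}z>0$, and
\[
(n-1)f_n(\nu)=n\log\frac{\nu+1}2+\log(1-z^n)
\]
is holomorphic with bounded imaginary part. The boundary values of $\operatorname{Im}f_n$ are $0$ on $(1,\infty)$ and $\frac\pi2\mu_n([\nu,1))$ on $(0,1)$. On the imaginary axis let $\phi=\arg(\nu+1)$, so that $z=e^{i(\pi-2\phi)}$. As $0<n(\pi-2\phi)<2\pi$, we have $\arg(1-z^n)=\frac12(n(\pi-2\phi)-\pi)$, and hence $\operatorname{Im}f_n=\frac\pi2$ there.

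The right-hand side of \eqref{eq:rep} is also holomorphic in the quadrant. Its imaginary part is bounded and has the same boundary values. The two sides therefore differ by a real constant, and both vanish at $\nu=1$. \qed

\subsection{Proof of \eqref{eq:kernel}}\label{sec:app-kernel}
Take a smooth partition of unity on the punctured torus into pieces on which $|k|$ is comparable to a dyadic number $\theta\lesssim1$. On such a piece, the spectrum of $\theta^{-2}h(k)$ lies in a fixed compact subset of $(0,\infty)$, and $|\partial^\beta(\theta^{-2}h)|\lesssim\theta^{-|\beta|}$. With a fixed contour in the right half-plane around that set,
\[
G_t(k)=\frac{\theta^{-1/2}}{2\pi i}\oint z^{-1/4}e^{-t\theta\sqrt z}\big(z-\theta^{-2}h(k)\big)^{-1}dz .
\]
Hence $|\partial^\beta G_t(k)|\lesssim\theta^{-1/2-|\beta|}e^{-ct\theta}$. Each finite difference contributes a further factor $\theta$. After integration by parts, the contribution of this piece to $D^jG_t(\ell)$ is $\lesssim\theta^{3/2+j}e^{-ct\theta}(1+\theta|\ell|)^{-p}$ for every $p$. Summation over $\theta$ gives \eqref{eq:kernel}. \qed

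\begin{thebibliography}{CEPD06}

\bibitem[BDO20]{BDO20}
J.~Braun, M.~H. Duong, and C.~Ortner. Thermodynamic limit of the transition rate of a crystalline defect. {\em Arch. Ration. Mech. Anal.}, 238, 2020. arXiv:1810.11643.

\bibitem[BKLS86]{BKLS86}
L.~Bombelli, R.~K. Koul, J.~Lee, and R.~D. Sorkin. Quantum source of entropy for black holes. {\em Phys. Rev. D}, 34:373--383, 1986.

\bibitem[BMW15]{BMW15}
P.~Bueno, R.~C. Myers, and W.~Witczak-Krempa. Universality of corner entanglement in conformal field theories. {\em Phys. Rev. Lett.}, 115:021602, 2015.

\bibitem[Bol25]{Bol25}
L.~Bollmann. An enhanced term in the Szeg\H{o}-type asymptotics for the free massless Dirac operator. Preprint, 2025.

\bibitem[BS77]{BS77}
M.~Sh. Birman and M.~Z. Solomyak. Estimates of singular numbers of integral operators. {\em Russian Math. Surveys}, 32(1):15--89, 1977.

\bibitem[BSW19]{BSW19}
V.~Beaud, J.~Sieber, and S.~Warzel. Bounds on the bipartite entanglement entropy for oscillator systems with or without disorder. {\em J. Phys. A}, 52:235202, 2019.

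\bibitem[CEP07]{CEP07}
M.~Cramer, J.~Eisert, and M.~B. Plenio. Statistics dependence of the entanglement entropy. {\em Phys. Rev. Lett.}, 98:220603, 2007.

\bibitem[CEPD06]{CEPD06}
M.~Cramer, J.~Eisert, M.~B. Plenio, and J.~Drei{\ss}ig. Entanglement-area law for general bosonic harmonic lattice systems. {\em Phys. Rev. A}, 73:012309, 2006.

\bibitem[CH07]{CH07}
H.~Casini and M.~Huerta. Universal terms for the entanglement entropy in $2+1$ dimensions. {\em Nucl. Phys. B}, 764:183--201, 2007.

\bibitem[CH09]{CH09}
H.~Casini and M.~Huerta. Entanglement entropy in free quantum field theory. {\em J. Phys. A}, 42:504007, 2009.

\bibitem[ECP10]{ECP10}
J.~Eisert, M.~Cramer, and M.~B. Plenio. Area laws for the entanglement entropy. {\em Rev. Mod. Phys.}, 82:277--306, 2010.

\bibitem[FM06]{FM06}
E.~Fradkin and J.~E. Moore. Entanglement entropy of 2D conformal quantum critical points: hearing the shape of a quantum drum. {\em Phys. Rev. Lett.}, 97:050404, 2006.

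\bibitem[HHC+16]{HHC16}
J.~Helmes, L.~E. Hayward Sierens, A.~Chandran, W.~Witczak-Krempa, and R.~G. Melko. Universal corner entanglement of Dirac fermions and gapless bosons from the continuum to the lattice. {\em Phys. Rev. B}, 94:125142, 2016.

\bibitem[H\"or85]{Hor85}
L.~H\"ormander. {\em The Analysis of Linear Partial Differential Operators III}. Springer, 1985.

\bibitem[HT07]{HT07}
T.~Hirata and T.~Takayanagi. AdS/CFT and strong subadditivity of entanglement entropy. {\em J. High Energy Phys.}, 02:042, 2007.

\bibitem[IK22]{IK22}
K.~Izyurov and M.~Khristoforov. Asymptotics of the determinant of discrete Laplacians on triangulated and quadrangulated surfaces. {\em Comm. Math. Phys.}, 394, 2022. arXiv:2007.08941.

\bibitem[JK04]{JK04}
B.-Q. Jin and V.~E. Korepin. Quantum spin chain, Toeplitz determinants and the Fisher--Hartwig conjecture. {\em J. Stat. Phys.}, 116:79--95, 2004.

\bibitem[Ken00]{Ken00}
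R.~Kenyon. The asymptotic determinant of the discrete Laplacian. {\em Acta Math.}, 185:239--286, 2000.

\bibitem[LSS14]{LSS14}
H.~Leschke, A.~V. Sobolev, and W.~Spitzer. Scaling of R\'enyi entanglement entropies of the free Fermi-gas ground state: a rigorous proof. {\em Phys. Rev. Lett.}, 112:160403, 2014.

\bibitem[McC67]{McC67}
C.~A. McCarthy. $c_p$. {\em Israel J. Math.}, 5:249--271, 1967.

\bibitem[NSS13]{NSS13}
B.~Nachtergaele, R.~Sims, and G.~Stolz. An area law for the bipartite entanglement of disordered oscillator systems. {\em J. Math. Phys.}, 54:042110, 2013.

\bibitem[PEDC05]{PEDC05}
M.~B. Plenio, J.~Eisert, J.~Drei{\ss}ig, and M.~Cramer. Entropy, entanglement, and area: analytical results for harmonic lattice systems. {\em Phys. Rev. Lett.}, 94:060503, 2005.

\bibitem[Pfi19]{Pfi19}
B.~Pfirsch. A Szeg\H{o} limit theorem for translation-invariant operators on polygons. {\em Math. Nachr.}, 292, 2019.

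\bibitem[Sav98]{Sav98}
G.~Savar\'e. Regularity results for elliptic equations in Lipschitz domains. {\em J. Funct. Anal.}, 152:176--201, 1998.

\bibitem[SG65]{SG65}
I.~E. Segal and R.~W. Goodman. Anti-locality of certain Lorentz-invariant operators. {\em J. Math. Mech.}, 14:629--638, 1965.

\bibitem[Sim05]{Sim05}
B.~Simon. {\em Trace Ideals and Their Applications}. American Mathematical Society, second edition, 2005.

\bibitem[Sre93]{Sre93}
M.~Srednicki. Entropy and area. {\em Phys. Rev. Lett.}, 71:666--669, 1993.

\end{thebibliography}

\end{document}
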